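\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=27mm]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\grad}{grad}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title[Balancing every rod structure]{Balancing Every Rod Structure in Five-Dimensional Minimal Supergravity}
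\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every admissible rod structure, with any number of bubbles and nondegenerate horizons, is realized by a regular asymptotically flat stationary biaxisymmetric solution of five-dimensional minimal supergravity. For each rod structure, all conical singularities can be removed on a nonempty open set of charges and horizon lengths. This answers the balancing question of Alaee, Khuri and Kunduri for every topology, with the number of parameters that they predicted. In particular, every closed simply connected toric four-manifold with a fixed point removed is the Cauchy surface of a smooth soliton, and any finite collection of spheres, rings and lens spaces is the horizon of a non-extremal equilibrium. The proof combines estimates for singular harmonic maps into $G_{2(2)}/SO(4)$ that are uniform in the rod data with an induction on the Brouwer degree of the cone angles.
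\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The exterior of a stationary five-dimensional spacetime with two commuting rotational symmetries has a half-plane as its orbit space. The boundary line is divided into rods. Over an axis rod one circle of the torus shrinks to a point, and over a horizon rod lies a component of the event horizon. The order of the rods and the list of shrinking circles form the rod structure, which determines the topology of the horizon and of the exterior \cite{HY}. The existence problem asks which rod structures belong to regular asymptotically flat solutions. We show that in minimal supergravity all admissible ones do.

In vacuum there are obstructions. Nontrivial horizonless solutions do not exist, and Lucietti and Tomlinson excluded the simplest black lens \cite{LT}. In minimal supergravity a magnetic flux can support a two-sphere in the exterior, called a bubble. Supersymmetric solitons with many bubbles were found in \cite{BW,BGL}, and Breunh\"older and Lucietti classified the supersymmetric biaxisymmetric solitons and black holes \cite{BL}. Their rod structures are special, and their horizons are degenerate.

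Without supersymmetry, solutions with bubbles have been found one topology at a time. They include the one-bubble soliton of Comp\`ere, Copsey, de Buyl and Mann \cite{CCBM,GW}, the capped black hole of Suzuki and Tomizawa \cite{ST}, and the recent non-extremal $L(2,1)$ black lens of Armas \cite{ArmasLens}. Black holes with two bubbles are investigated in \cite{ST2}. Non-supersymmetric geometries with several bubbles are known in larger theories or with Kaluza--Klein ends \cite{BBKT,BH}.

The general theory rests on a reduction to harmonic maps with values in $G_{2(2)}/SO(4)$ \cite{G2}, which gives uniqueness theorems \cite{TYI,ArmasUnique}. Alaee, Khuri and Kunduri constructed the harmonic map for arbitrary rod lengths and charges, under a compatibility condition on consecutive rods \cite{AKK}. The resulting spacetime may have a conical singularity on each finite axis rod. They left open whether these singularities can be removed, even for solitons. They also predicted that balanced solutions with $k$ finite axis rods and $h$ horizons depend on $k+4h$ parameters.

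Our main result is Theorem~\ref{thm:main}. For every admissible rod structure there is a nonempty open subset of the $(k+4h)$-dimensional space of charges and horizon lengths on which the $k$ axis lengths can be chosen to make every cone angle $2\pi$. The solutions are smooth on the axes and across the horizons, and their exteriors are globally hyperbolic. No rods are added to the prescribed structure, and no compatibility condition is needed.

The first ingredient is a set of estimates whose constants depend only on the number of rods. They follow from the maximum principle for the Jacobi fields generated by translation and dilation. They show that the cone angles of the surviving rods vary continuously when other rods shrink to points.

The second ingredient is a computation of signs for two short rod structures. Write $2\pi e^{b}$ for the cone angle of a rod. For a single bubble of length $\ell$ with fixed nonzero flux, and with vector $(\alpha_1,\alpha_2)$ in the basis of its two neighbours, we prove
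\[
 b=\tfrac12\log\ell+O(1)\quad(\ell\to0),\qquad
 b\longrightarrow\log(|\alpha_1|+|\alpha_2|)\quad(\ell\to\infty).
\]
Thus the bubble can be balanced whenever $|\alpha_1|+|\alpha_2|>1$. The second structure is a thin ring, whose tension dominates at large radius and whose angular momentum dominates at small radius.

The third ingredient is an insertion principle. A small copy of one configuration can be placed at a corner of another, and the Brouwer degrees of the two balance problems multiply. Every rod structure is assembled from bubbles and rings in this way, after which the horizons are opened.

Several of the techniques have precedents. The harmonic maps are constructed by Weinstein's method \cite{Weinstein}. Li and Sun removed the conical singularities of toric Ricci-flat four-manifolds by a topological argument based on degenerations of the rods \cite{LiSun}. We follow Aksteiner \cite{Aksteiner} in studying the logarithmic cone errors on the orthant of lengths through cluster models normalized by their two exterior rods. The constant $|\alpha_1|+|\alpha_2|$ is that of his diamond test. The reduction of the rod sequence is the classical one for torus actions \cite{OR}. For axis regularity we use the relation with Yang's equation \cite{Witten}, together with a lift to $\C^2$ of the kind used by Kronheimer for singular monopoles \cite{Kronheimer}.

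\paragraph{Conventions and organization.}
We use cylindrical coordinates $(\rho,z)$ on $\R^3$, and all maps are axisymmetric. Given an origin on the axis, put $r=(\rho^2+z^2)^{1/2}$ and
\[
 x_1=r_1^2=r+z,\qquad x_2=r_2^2=r-z,\qquad \rho=r_1r_2 .
\]
The symbol $*$ denotes the Hodge star of the half-plane. We write $a\simeq a'$ when $a/a'$ is bounded above and below by positive constants.

Section~\ref{sec:map} describes the harmonic map and its boundary data. Section~\ref{sec:dependence} proves the uniform estimates, Section~\ref{sec:short} treats the bubble and the ring, and Section~\ref{sec:balance} proves the existence theorem. Appendix~\ref{app} constructs the harmonic map and proves smoothness of the balanced spacetimes.

\section{The harmonic-map description}\label{sec:map}

This section fixes the normalization of the reduced equations and encodes each axis rod by a long root vector of $\mathfrak g_2$.

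\subsection{Rod structures and regular solutions}
The bosonic field equations of minimal supergravity are
\begin{equation}\label{eq:field}
 R_{ab}=\tfrac12F_{ac}F_b{}^c-\tfrac1{12}F_{cd}F^{cd}g_{ab},\qquad
 dF=0,\qquad d{\star}F+\tfrac1{\sqrt3}F\wedge F=0 .
\end{equation}
We consider solutions invariant under $\partial_t,\partial_{\phi^1},\partial_{\phi^2}$, where both angles have period $2\pi$. A vector $v\in\R^2$ stands for $v^i\partial_{\phi^i}$, and its sign is immaterial.

A \emph{rod structure} is a sequence of primitive integral vectors
\[
 v_0=(1,0),\quad v_1,\ \ldots,\ v_k,\quad v_{k+1}=(0,1),
\]
in which each junction between consecutive vectors is marked as a nut or as a horizon. It is \emph{admissible} if $\det(v_j,v_{j+1})=\pm1$ at each nut. This is exactly the condition that the associated four-dimensional space $\Sigma$ be a manifold \cite{HY}. A horizon whose neighbours have determinant $\pm p$ is $S^1\times S^2$ if $p=0$, is $S^3$ if $p=1$, and is a lens space $L(p,q)$ otherwise.

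A solution with this rod structure is \emph{regular} if the following hold.
\begin{enumerate}
\item The fields $g,F$ are smooth on $\R\times\Sigma$, and the slices $t=\mathrm{const}$ are spacelike Cauchy surfaces.
\item Over each horizon rod the fields extend smoothly across a bifurcate Killing horizon.
\item In Cartesian coordinates with radius $R$ on the end, $g-g_{\mathrm{Mink}}=O(R^{-3/2})$ and $F=O(R^{-5/2})$, and each derivative gains a factor $R^{-1}$.
\end{enumerate}
Ergoregions are allowed. A regular solution without horizons is a \emph{soliton}.

\subsection{Reduction of the field equations}
The potentials are a positive symmetric $2\times2$ matrix $\lambda$, with determinant $f$ and inverse $\lambda^{ij}$, and five functions $\psi_i,\chi,\zeta_i$. Put
\[
 \Upsilon=d\chi+\psi_1d\psi_2-\psi_2d\psi_1,\qquad
 \Theta_i=d\zeta_i+\psi_i(3\,d\chi+\psi_1d\psi_2-\psi_2d\psi_1).
\]
The potentials are global coordinates on $X=G_{2(2)}/SO(4)$, whose metric is
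\begin{equation}\label{eq:target}
 \tr(\lambda^{-1}d\lambda)^2+(d\log f)^2+6\lambda^{ij}d\psi_id\psi_j
 +6f^{-1}\Upsilon^2+2f^{-1}\lambda^{ij}\Theta_i\Theta_j .
\end{equation}
We use the reduction of \cite{G2,TYI,AKK} in the following form. If $\Phi$ is a harmonic map from $\R^3\setminus\{\rho=0\}$ to $X$, then the equations
\begin{equation}\label{eq:quadrature}
 d\beta^i=\frac\rho f\,\lambda^{ij}{*\Theta_j},\qquad
 \nu_\rho=\frac\rho8\bigl(|\Phi_\rho|^2-|\Phi_z|^2\bigr),\qquad
 \nu_z=\frac\rho4\langle\Phi_\rho,\Phi_z\rangle
\end{equation}
are integrable. With $\vartheta^i=d\phi^i+\beta^idt$ and a suitable orientation, the fields
\begin{equation}\label{eq:fields}
 g=-\frac{\rho^2}f\,dt^2+\frac{e^{2\nu}}f(d\rho^2+dz^2)+\lambda_{ij}\vartheta^i\vartheta^j,\qquad
 \frac F{\sqrt3}=\vartheta^i\wedge d\psi_i-\frac\rho f\,dt\wedge{*\Upsilon}
\end{equation}
solve \eqref{eq:field} for $\rho>0$.

\subsection{The matrix representation}
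Let $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Using blocks of sizes $1,2,1,2,1$, define $7\times7$ matrices $P_i,Y,Z_i$ by
\begin{equation}\label{eq:generators}
 \psi\cdot P+\chi Y+\zeta\cdot Z=
 \begin{pmatrix}
 0&0&0&0&0\\
 \mathsf J\psi&0&0&0&0\\
 \sqrt2\,\chi&\sqrt2\,\psi^T&0&0&0\\
 -\zeta&-\chi\mathsf J&-\sqrt2\,\psi&0&0\\
 0&\zeta^T&-\sqrt2\,\chi&-(\mathsf J\psi)^T&0
 \end{pmatrix}.
\end{equation}
They span the Lie algebra $\mathfrak n$ of a nilpotent group $\cN$, with nonzero brackets
\begin{equation}\label{eq:brackets}
 [P_1,P_2]=2Y,\qquad [P_i,Y]=3Z_i .
\end{equation}
For $B\in GL_2(\R)$ put $L(B)=\diag(\det B,B,1,B^{-T},\det B^{-1})$. These matrices normalize $\cN$. Together with $\cN$ and $\cN^T$ they generate $G=G_{2(2)}$ in its seven-dimensional representation.

Set
\begin{equation}\label{eq:Phi}
 n=\exp(\psi\cdot P)\exp(\chi Y+\zeta\cdot Z),\qquad \Phi=n^TL(\lambda)\,n .
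\end{equation}
Then $dn\,n^{-1}=d\psi\cdot P+\Upsilon Y+\Theta\cdot Z$, and \eqref{eq:target} equals $\frac12\tr(\Phi^{-1}d\Phi)^2$. Thus $X=\{a^Ta:a\in G\}$, and $G$ acts isometrically by $\Phi\mapsto a^T\Phi a$. We write $d$ for the distance in $X$, which has nonpositive curvature. The action of $\cN$, which we call \emph{translation}, leaves \eqref{eq:fields} unchanged. The action of $L(B)$ is a linear change of the angles.

For $\xi\in\mathfrak g_2$ let $|\xi|_\Phi^2=\frac12\tr(\xi\Phi^{-1}\xi^T\Phi)$, so that $|a^{-1}\xi a|_{a^T\Phi a}=|\xi|_\Phi$. Minkowski space corresponds to
\begin{gather*}
 \Phi_0=L\bigl(\diag(r_1^2,r_2^2)\bigr)=r_1^{2A_1}r_2^{2A_2},\\
 A_1=\diag(1,1,0,0,-1,0,-1),\qquad A_2=\diag(1,0,1,0,0,-1,-1).
\end{gather*}
Root vectors always refer to the Cartan subalgebra spanned by $A_1,A_2$. Put $E(v)=(v\cdot Z)^T$, $E_1=Z_1^T$ and $E_2=Z_2^T$, and define $E_3$ by $\exp E_3=L\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The vectors $E_1,E_2,E_3$ are long root vectors with coroots $A_1,A_2,A_1-A_2$. At $\Phi_0$, vectors of distinct roots are orthogonal, and up to constant factors their norms are
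\begin{equation}\label{eq:weights}
\begin{array}{c|cccccc}
 \xi&P_i&Y&Z_i&E_1&E_2&E_3\\ \hline
 |\xi|_{\Phi_0}&r_i^{-1}&\rho^{-1}&(\rho r_i)^{-1}&r_1^2r_2&r_1r_2^2&r_1r_2^{-1}
\end{array}
\end{equation}
The exponent of $r_i$ is the eigenvalue of $\ad A_i$.

\subsection{Labels and rays}
For $v\ne0$ let $\cN_v=\{\exp(\psi\cdot P):\psi\cdot v=0\}$. This group commutes with $E(v)$. Along an axis rod with vector $v$, the matrix $n$ of \eqref{eq:Phi} will take values in one coset $\cN_vn_*$. We call this coset the \emph{charge} of the rod. Its four coordinates play the role of the potential constants of \cite{AKK}. The \emph{label} of the rod is
\[
 e=n_*^{-1}E(v)\,n_* .
\]
Since $L(B)^{-1}E(v)L(B)=E(B^{-1}v)/\det B$, every such label is conjugate to a long root vector. A horizon rod has label $0$.

An \emph{$e$-ray} is a curve $\gamma(\rho)=a^T\rho^{2A}a$, where $a\in G$ and $aea^{-1}$ is a root vector with coroot $A$. A $0$-ray is a constant curve. The stabilizer of the line $\R aea^{-1}$ is the parabolic subgroup of those $p$ for which $\rho^Ap\rho^{-A}$ stays bounded as $\rho\to0$, and it acts transitively on $X$. Hence exactly one $e$-ray has a given value at a given $\rho$. By convexity, the distance between two $e$-rays does not increase as $\rho$ decreases. For $e\neq0$, differentiation of $|e|^2$ at $a^Ta$ gives
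\begin{equation}\label{eq:gradient}
 \rho\gamma'(\rho)=4\grad\log|e|,\qquad |\rho\gamma'(\rho)|^2=8 .
\end{equation}

By the Bruhat decomposition, any two labels are simultaneously conjugate to root vectors or zero. A nonzero flux or angular momentum allows the same for three consecutive labels.

\begin{lemma}[Straightening three labels]\label{lem:straight}
Let $q\ne0$, and let $e$ be one of
\begin{enumerate}
\item[(i)] $\exp(-qP_2)E(v)\exp(qP_2)$, with $v$ not parallel to $(1,0)$;
\item[(ii)] $\exp(-qZ_2)E_1\exp(qZ_2)$.
\end{enumerate}
Then some element of $G$ commutes with $E_1,E_2$ and conjugates $e$ to a multiple of $E_3$.
\end{lemma}
\begin{proof}
Let $Q=P_2$ in case (i) and $Q=Z_2$ in case (ii). For a suitable $t$, the element $\exp(tQ^T)\exp(-qQ)\exp(tQ^T)$ represents the reflection in the root of $Q$. The matrix $Q^T$ commutes with every $E(v)$, because the $Z_i$ are central in $\mathfrak n$. Hence $\Ad(\exp tQ^T)e$ is the image of $E(v)$, respectively $E_1$, under this reflection.

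In case (ii) the image is a multiple of $E_3$. In case (i) the reflection fixes the root of $E_1$ and sends that of $E_2$ to that of $E_3$. The image is therefore $c_1E_1+c_3E_3$ with $c_3\ne0$. Since $[E_2,E_3]$ is a nonzero multiple of $E_1$, conjugation by a suitable $\exp(t'E_2)$ removes the first term.
\end{proof}

\section{Dependence on the rod data}\label{sec:dependence}

In this section the rod vectors are arbitrary nonzero real vectors, and no condition is imposed on consecutive rods. This class of data is closed under collisions.

\subsection{The singular harmonic map}
\emph{Rod data} consist of break points $z_1<\dots<z_N$ and a label $e_j$ on each complementary interval $I_j$, where
\[
 e_0=n_-^{-1}E_1n_-,\qquad e_N=n_+^{-1}E_2n_+,\qquad n_\pm\in\cN .
\]
Let $\delta$ denote the distance in $\R^3$ to the set of break points.

Fix a smooth function $\sigma$ of the polar angle that equals $1$ on the lower half of the double cone $\rho\le r/2$ and $0$ on its upper half. For a map $\Psi$ and $\xi\in\mathfrak n$, put
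\[
 \Psi^\xi=\exp(\sigma\xi)^T\,\Psi\exp(\sigma\xi).
\]
This operation translates the charges below the origin by $\exp\xi$ and leaves those above it unchanged. If $\Psi$ is harmonic and $|d\Psi|\le C/\rho$, the tension of $\Psi^\xi$ is supported in $\rho\ge r/2$ and satisfies
\begin{equation}\label{eq:tension}
 |\tau(\Psi^\xi)|\le C\bigl(|\xi|_\Psi+|\xi|_\Psi^2\bigr)r^{-2}.
\end{equation}

After a translation, $n_+=1$ and $n_-=\exp\xi$. A \emph{solution} for the rod data is a harmonic map $\Phi$ on $\rho>0$ with two properties.
\begin{enumerate}
\item[(a)] On bounded sets, $d(\Phi(\rho,z),\gamma_j(\rho))\le C(1+|\log\delta|)$ for $z\in I_j$, where $\gamma_j$ is a fixed $e_j$-ray.
\item[(b)] At infinity, $d(\Phi,\Phi_0^\xi)\to0$.
\end{enumerate}
By \eqref{eq:weights}, condition (b) does not depend on the origin or on the coset representatives $n_\pm$.

For two maps into $X$ one has $\Delta\,d(\Phi,\Psi)\ge-|\tau(\Phi)|-|\tau(\Psi)|$ weakly. The axis has zero capacity. It is therefore removable in the maximum principle for functions that are locally bounded above, apart from logarithmic growth at finitely many points. We use this without further comment.

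\begin{proposition}[Existence and uniqueness]\label{prop:exist}
All rod data have exactly one solution.
\end{proposition}
Uniqueness follows from the maximum principle. Existence is proved in Appendix~\ref{app:exist}.

For the local structure, regard $r_i$ as $|w_i|$ with $(w_1,w_2)\in\C^2$. Given diagonal integral matrices $A',A''$, put
\begin{equation}\label{eq:H}
 \mathsf w=w_1^{A'}w_2^{A''},\qquad \Xi=\mathsf w^*\mathsf w,\qquad \Phi=\mathsf w^*H\mathsf w .
\end{equation}

\begin{lemma}[Smoothness in the complex gauge]\label{lem:Yang}
Let $\Phi$ be harmonic, and suppose that $d(\Phi,\Xi)\le D$ on an open subset of $\C^2$, off the coordinate axes. Then $H$ extends to a smooth positive Hermitian matrix on that set. On compact subsets its derivatives are bounded in terms of $D$. Two such maps satisfy $\|H-H'\|_{C^j}\le C_{j,D}\sup d(\Phi,\Phi')$ there.
\end{lemma}
The proof is in Appendix~\ref{app:Yang}. To apply the lemma to a solution, place the origin at a break point. Conjugate the two adjacent labels to root vectors and let $A',A''$ be their coroots, taking zero for a horizon. By (a), the subharmonic function $d(\Phi,\Xi)$ grows at most logarithmically at the origin, so it is bounded there. Thus $H$ is smooth over the break point and over both adjacent open rods.

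The lemma also applies on rescaled annuli near infinity, with $(A',A'')=(A_1,A_2)$. In the upper and lower parts of the end we first translate so that $n_+=1$ or $n_-=1$, respectively. Then $H\to I$ together with all scale-invariant derivatives.

The matrix $\Phi^{-1}r_i\partial_{r_i}\Phi$ equals $2\mathsf w^{-1}\mathcal J_i\mathsf w$, where
\[
 \mathcal J_1=A'+w_1H^{-1}\partial_{w_1}H,\qquad
 \mathcal J_2=A''+w_2H^{-1}\partial_{w_2}H .
\]
Since $2r\partial_z=r_1\partial_{r_1}-r_2\partial_{r_2}$ and $2r\partial_r=r_1\partial_{r_1}+r_2\partial_{r_2}$, we obtain
\begin{equation}\label{eq:currents}
 |r\Phi_z|^2=\tfrac12\tr(\mathcal J_1-\mathcal J_2)^2,\qquad
 |r\Phi_r|^2=\tfrac12\tr(\mathcal J_1+\mathcal J_2)^2 .
\end{equation}
Both quantities are locally bounded along the rods. Their limits at each break point and at infinity are at most $8$, because a long coroot has $\tr A^2=4$.

\subsection{Estimates independent of the data}
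\begin{lemma}[Uniform estimates]\label{lem:uniform}
Every solution satisfies the following, with $C$ depending only on $N$.
\begin{enumerate}
\item $|\Phi_z|\le C/\delta$ and $|d\Phi|\le C/\rho$.
\item Let $z\in I_j$, $\delta_z=\delta(0,z)$ and $\rho\le\rho_0\le\delta_z$. The $e_j$-ray with $\gamma(\rho_0)=\Phi(\rho_0,z)$ satisfies
\[
 d\bigl(\Phi(\rho,z),\gamma(\rho)\bigr)\le C\rho_0/\delta_z .
\]
\item For each axis rod there is a constant $b_j$ such that, for $z\in I_j$ and $\rho\le\delta_z$,
\[
 \bigl|\log|e_j|_\Phi-\log\rho-\nu-b_j\bigr|\le C\rho/\delta_z .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Translations and dilations of $\R^3$ preserve harmonic maps. Hence $\Phi_z$ and $W=\rho\Phi_\rho+(z-z_0)\Phi_z$ are Jacobi fields, and their norms are subharmonic. Let $R_i$ be the distance to $z_i$. By \eqref{eq:currents} and the maximum principle,
\[
 |\Phi_z|\le\sum_i\frac3{R_i},\qquad |W|\le3+\sum_i\frac{3|z_i-z_0|}{R_i}.
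\]
Evaluating the second inequality at $z=z_0$ gives $\rho|\Phi_\rho|\le3(N+1)$. This proves (1).

Interior estimates for the Jacobi equation on balls of radius $\rho/2$ now give $|\nabla\Phi_z|\le C/(\rho\delta)$. By the harmonic-map equation, the curve $c(t)=\Phi(e^t,z)$ has acceleration $-\rho^2\nabla_z\Phi_z$, of norm at most $Ce^t/\delta_z$. The function
\[
 t\longmapsto d\bigl(c(t),\gamma(e^t)\bigr)+Ce^t/\delta_z
\]
is therefore convex. It is bounded as $t\to-\infty$ by (a), so it is nondecreasing. This proves (2).

On the interval $\log\rho_0-1\le t\le\log\rho_0$, the curve $c$ is within $O(\rho_0/\delta_z)$ both of $\gamma$ and of the geodesic tangent to $c$ at the right endpoint. The velocities of these two geodesics thus differ by $O(\rho_0/\delta_z)$. In view of \eqref{eq:gradient}, this means
\[
 \rho\Phi_\rho=4\grad\log|e_j|+O(\rho/\delta_z).
\]
Inserting this in \eqref{eq:quadrature} shows that $\log|e_j|_\Phi-\log\rho-\nu$ has $\rho$-derivative $O(1/\delta_z)$ and $z$-derivative $O(\rho/\delta_z^2)$. This proves (3).
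\end{proof}

We fix the additive constant in $\nu$ by $b_0=0$ and call $b_j$ the \emph{cone error}. Appendix~\ref{app:complete} shows that the cone angle of an integral rod is $2\pi e^{b_j}$. If two axis rods of length at least $cl$ meet at $z_*$, then (1) and (3) give
\begin{equation}\label{eq:difference}
 b_j-b_{j+1}=\log\frac{|e_j|_{\Phi(l,z_*)}}{|e_{j+1}|_{\Phi(l,z_*)}}+O(1),
\end{equation}
with an error depending only on $N$ and $c$.

We also need an exact formula. In \eqref{eq:H} take $(A',A'')=(A_1,\iota A_2)$ with $\iota\in\{0,1\}$, and put
\[
 e^{2\varphi}=\frac{(x_1+x_2)e^{2\nu}}{x_1x_2^\iota},\qquad T_{ij}=\tfrac12\tr\mathcal J_i\mathcal J_j .
\]
The equations for $\nu$ in \eqref{eq:quadrature} become
\begin{equation}\label{eq:varphi}
 2(x_1\partial_{x_1}+x_2\partial_{x_2})\varphi=T_{12}-\iota,\qquad
 4(\partial_{x_1}-\partial_{x_2})\varphi=\frac{T_{11}-2}{x_1}-\frac{T_{22}-2\iota}{x_2}.
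\end{equation}
Where $H$ is smooth, the $T_{ij}$ are smooth torus-invariant functions, hence smooth functions of $(x_1,x_2)$. The two numerators vanish at $x_1=0$ and $x_2=0$, respectively, so both right sides are smooth. On a rod in $\{x_1=0\}$ with label $E_1$,
\begin{equation}\label{eq:b-exact}
 b=\log|E_1|_H-\varphi,\qquad |\xi|_H^2=\tfrac12\tr(\xi H^{-1}\xi^*H).
\end{equation}

\subsection{Comparison and continuity}
The next estimate shows that a cluster of diameter $a$ has an effect of order $a/r$, apart from the total charge that it carries. Nothing is assumed about the labels inside the cluster.

\begin{lemma}[Comparison outside a cluster]\label{lem:compare}
Let $\Phi,\Psi$ be solutions, or images of solutions under $G$, with at most $N$ break points. Let $r$ be the distance to a point of the axis, and let $0<2a<R\le\infty$. Suppose that neither map has a break point in $a/2\le r\le2a$, and that $\Phi$ and $\Psi^\xi$ have the same labels in $a/2\le r\le 2R$. Suppose also that
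\[
 |\xi|_\Psi\le Kr^{-1/2}\quad\text{on }\{a\le r\le R,\ \rho\ge r/2\},\qquad K\le a^{1/2}.
\]
Put $u=d(\Phi,\Psi^\xi)$ and $u_R=\sup_{r=R}u$, taking the upper limit if $R=\infty$. Then
\[
 u\le C_N\bigl(u_R+a/r+Kr^{-1/2}\bigr)\qquad(a\le r\le R).
\]
\end{lemma}
\begin{proof}
Put $S=\sup_{r=a}u$. By \eqref{eq:tension} we have $\Delta u\ge-CKr^{-5/2}$. Since $\Delta r^{-1/2}=-\frac14r^{-5/2}$, the maximum principle gives
\begin{equation}\label{eq:barrier}
 u\le u_R+Sa/r+CKr^{-1/2}.
\end{equation}
Consider a point of the sphere $r=a$ with $\rho<a/4$, and increase $\rho$ to $a/4$ at fixed $z$. By Lemma~\ref{lem:uniform}(2), both maps stay within a bounded distance of rays with the same label. Hence $u$ decreases by at most $C$. On the connected set $\{a\le r\le2a,\ \rho\ge a/4\}$ both maps have gradient at most $C/a$. It follows that $S\le\sup_{r=2a}u+C$. Together with \eqref{eq:barrier} this gives $S\le u_R+S/2+C$, which bounds $S$.
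\end{proof}

\begin{proposition}[Continuity through collisions]\label{prop:cont}
Consider a sequence of rod data whose $N$ break points converge, with coalescence allowed. Suppose that each interval that does not shrink to a point is either always a horizon, or has a fixed vector and a convergent charge. Then the solutions converge smoothly on compact subsets of $\rho>0$ to the solution for the limiting data. The cone errors of the surviving axis rods converge.
\end{proposition}
\begin{proof}
Translate so that $n_+=1$. Lemma~\ref{lem:compare}, with $\Psi=\Phi_0$, $R=\infty$ and a large fixed $a$, gives $d(\Phi,\Phi_0^\xi)\le Cr^{-1/2}$ for $r\ge a$, uniformly along the sequence. By Lemma~\ref{lem:uniform}(1), a subsequence converges smoothly on compact sets to a harmonic map satisfying (b). Estimates (1) and (2) pass to the limit. They imply (a): use (2) for $\rho\le\delta_z$ and integrate (1) for $\rho\ge\delta_z$. Uniqueness identifies the limit, and (3) gives convergence of the cone errors.
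\end{proof}

For $t>0$, let $\Delta_t$ be the automorphism of $\mathfrak n$ and $\cN$ that multiplies $P_i,Y,Z_i$ by $t^{1/2},t,t^{3/2}$. To \emph{scale} rod data by $t$, we multiply the break points by $t$ and apply $\Delta_t$ to the charges. This is a homothety of the spacetime, and it preserves the cone errors. Letting $t\to0$ in Proposition~\ref{prop:cont} shows that $b_N=b_0=0$.

\subsection{Smooth completion}
Charges on an admissible rod structure are \emph{compatible} if the two cosets at each nut intersect.

\begin{proposition}[Regularity of balanced data]\label{prop:complete}
Consider an admissible rod structure with compatible charges and positive rod lengths. If all cone errors vanish, then \eqref{eq:fields} is a regular solution with this rod structure.
\end{proposition}
The proof is in Appendix~\ref{app:complete}. It remains to solve $k$ equations for the $k$ finite axis lengths.

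\section{Cone errors of short chains}\label{sec:short}

A \emph{chain} is a sequence $v_0=(1,0),v_1,\ldots,v_k,v_{k+1}=(0,1)$ of nonzero real vectors, regarded as consecutive axis rods. \emph{Charges for a chain} are cosets $\cN_{v_j}n_j$ such that consecutive cosets intersect whenever their vectors are independent. A junction of parallel vectors is unconstrained, and will later be opened into a ring horizon.

For fixed charges, the cone errors of the finite rods form a continuous map
\[
 b:(0,\infty)^k\longrightarrow\R^k
\]
of the lengths. The charges are \emph{essential} if there is an open set $U\Subset(0,\infty)^k$ such that $b\ne0$ on $\partial U$ and $\deg(b,U,0)\ne0$. For $k=0$ all charges are essential by convention.

\subsection{Two models for a single rod}
\begin{lemma}[A short rod with flux]\label{lem:short}
Suppose that three consecutive labels are simultaneously conjugate to multiples of $E_3,E_1,E_2$. Fix all labels. Let the middle length $\ell$ tend to zero, while the other lengths stay in a compact subset of $(0,\infty)$. Then the middle cone error is $\frac12\log\ell+O(1)$.
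\end{lemma}
\begin{proof}
Apply the conjugation, and let the middle rod be $(-\ell,0)$. Put
\begin{gather*}
 U_-=\log\Bigl(\sqrt{\rho^2+(z+\ell)^2}+z+\ell\Bigr),\qquad U_+=\log(r-z),\\
 \Xi_\ell=\exp\bigl((A_1-A_2)U_-+A_1(2\log\rho-U_--U_+)+A_2U_+\bigr).
\end{gather*}
The map $\Xi_\ell$ is harmonic and satisfies (a) for the three labels. By Proposition~\ref{prop:cont} and Lemma~\ref{lem:uniform}(2), $d(\Phi,\Xi_\ell)$ is bounded on a small fixed sphere, uniformly in $\ell$. The maximum principle gives the same bound inside the sphere.

At $(\rho,z)=(\ell,0)$ we have $U_\pm=\log\ell+O(1)$, so $\Phi$ is at bounded distance from $\ell^{A_1}$. At that point $|E_1|_\Phi\simeq\ell$ and $|E_2|_\Phi\simeq\ell^{1/2}$. The cone error of the upper neighbour is bounded by Proposition~\ref{prop:cont}, and \eqref{eq:difference} gives the result.
\end{proof}

\begin{lemma}[A rod without flux]\label{lem:GH}
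For the chain $(1,0),(\alpha_1,\alpha_2),(0,1)$ with $\alpha_1\alpha_2\ne0$ and all $n_j=1$, the cone error is $\log(|\alpha_1|+|\alpha_2|)$.
\end{lemma}
\begin{proof}
After changing the signs of the angles, the middle vector is $(|\alpha_1|+|\alpha_2|)(m_2,-m_1)$ with $m_i>0$ and $m_1+m_2=1$. Put $V=\sum m_i/R_i$ and $W=\sum m_i(z-z_i)/R_i$. The solution is the product of time with the Gibbons--Hawking metric \cite{GH}
\[
 \frac V2(d\rho^2+dz^2)+\frac{\bigl((1+W)d\phi^1+(1-W)d\phi^2\bigr)^2}{2V}
 +\frac{V\rho^2}2(d\phi^1-d\phi^2)^2 .
\]
Here $f=\rho^2$, and $W$ equals $-1$, $m_1-m_2$ and $1$ on the three rods. The vanishing vectors are therefore $(1,0)$, $(m_2,-m_1)$ and $(0,1)$. For each of them $\lambda(v,v)\sim V\rho^2/2$, so each has cone error zero. Multiplying a vector by $c>0$ adds $\log c$ to its error.
\end{proof}

\subsection{The bubble}
\begin{proposition}[Essential bubbles]\label{prop:bubble}
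If $\alpha_1\alpha_2\ne0$ and $|\alpha_1|+|\alpha_2|>1$, then the chain $(1,0),(\alpha_1,\alpha_2),(0,1)$ has essential charges.
\end{proposition}
\begin{proof}
Let the two upper cosets contain $1$, and let the lowest contain a nontrivial element of $\cN_{(\alpha_1,\alpha_2)}$. In the basis formed by the last two vectors, the labels are as in Lemma~\ref{lem:straight}(i). Hence $b\to-\infty$ as $\ell\to0$, by Lemma~\ref{lem:short}. For $\ell\to\infty$, scale the rod to unit length. The charges then tend to the trivial ones, and $b\to\log(|\alpha_1|+|\alpha_2|)>0$ by Proposition~\ref{prop:cont} and Lemma~\ref{lem:GH}.
\end{proof}

\subsection{The ring}
We use one further exact solution, the static extremal member of Emparan's family of dipole rings \cite{Emparan}. Define $-1\le x\le1$ and $y\le-1$ by
\[
 r_1^2=\frac{2(1-x^2)}{(x-y)^2},\qquad r_2^2=\frac{2(y^2-1)}{(x-y)^2}.
\]
The rods $z<-1$, $-1<z<0$ and $z>0$ are $x=-1$, $x=1$ and $y=-1$. For $0<p<1$ put $\Omega=(1-py)/(1-px)\ge1$ and $\eps=2\sqrt2\,p/\sqrt{1-p^2}$. The solution $\Psi_\eps$ has
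\begin{equation}\label{eq:Emparan}
 \lambda=\diag(\Omega^2r_1^2,\Omega^{-1}r_2^2),\qquad
 \psi_1=\frac{\eps(1+p)(1-x)}{2(1-px)},\qquad \psi_2=\chi=\zeta_i=0 .
\end{equation}
Its labels are $\exp(-\eps P_1)E_1\exp(\eps P_1)$, $E_1$ and $E_2$. Its orbit-space metric is a constant multiple of $(1-px)(1-py)^2(dr_1^2+dr_2^2)$. The finite rod therefore has cone error
\begin{equation}\label{eq:strut}
 \frac32\log\frac{1+p}{1-p}>\eps\qquad\text{for small }\eps>0 .
\end{equation}

\begin{proposition}[Essential rings]\label{prop:ring}
Let $v$ be independent of $(1,0)$. The chains
\[
 (1,0),\ v,\ (1,0),\ (0,1)\qquad\text{and}\qquad (1,0),\ (1,0),\ (0,1)
\]
have essential charges. So do their mirror images, obtained by reversing the order and exchanging the two coordinates.
\end{proposition}
\begin{proof}
The last statement follows from the reflection $z\mapsto-z$. Consider the first chain, and write $v=c(-\kappa,1)$. For $0<\theta<1$, choose the charges whose cosets meet at the three break points in
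\[
 \exp\bigl(\theta(P_1+\kappa P_2)\bigr)\exp P_2,\qquad \exp P_2,\qquad 1 .
\]
Put $s=\ell_2^{-1/2}$, $\ell=\ell_1/\ell_2$ and $\eps=\theta s$. After scaling, the break points are $-1-\ell,-1,0$, and the labels are
\[
 \exp(-\xi)E_1\exp\xi,\qquad e_1=\exp(-sP_2)E(v)\exp(sP_2),\qquad E_1,\qquad E_2 .
\]
Here $\exp\xi=\exp(-(s+\kappa\eps)P_2)\exp(\eps(P_1+\kappa P_2))\exp(sP_2)$. By \eqref{eq:brackets},
\begin{equation}\label{eq:xi}
 \xi=\eps P_1+\bigl(2\eps s+O(\eps^2)\bigr)Y+O(\eps^3)Z_1-\bigl(3\eps s^2+O(\eps^2s)\bigr)Z_2 .
\end{equation}
Set $\mu=\eps(1+s^2)$. We determine the signs of the cone errors on the four sides of the region
\begin{equation}\label{eq:box}
 s_0\le s\le s_1=(J/\theta)^{1/3},\qquad \ell_-\le\ell\le\eta\mu .
\end{equation}
The constants are chosen in the following order: $J>1$ large, and then $\eta,\theta,s_0,\ell_-$ small. In this region $\mu\le2J$ and $\eps\le\theta^{2/3}J^{1/3}$. Implied constants may depend on $v$, and other dependences are indicated.

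In the rest of the proof, $r$ and the cutoff $\sigma$ are centred at $z=-1$, while $r_1,r_2$ and $\Phi_0$ remain centred at $z=0$. In the sector $\rho\ge r/2$,
\begin{equation}\label{eq:sector}
 r_1\simeq\min(r,r^{1/2}),\qquad r_2\simeq\max(1,r^{1/2}).
\end{equation}

\emph{Step 1: $b_2<0$ at $s=s_1$.}
On this side $\eps s^2=J$, and $\xi\to-3JZ_2$ as $\theta\to0$. Let $(\theta,\eta)\to0$ with $0\le\ell\le\eta\mu$. By Proposition~\ref{prop:cont}, $b_2$ tends to the cone error of a rod of unit length in the data with labels
\[
 \exp(3JZ_2)E_1\exp(-3JZ_2),\qquad E_1,\qquad E_2 .
\]
Scaling replaces $J$ by $1$ and the length by $J^{-2/3}$. By Lemmas~\ref{lem:straight}(ii) and~\ref{lem:short}, this error is negative for large $J$. Fix such a $J$. Then $b_2<0$ at $s=s_1$ for $0\le\ell\le\eta\mu$, provided that $\theta$ and $\eta$ are small.

\emph{Step 2: $b_2>0$ at $s=s_0$.}
Fix $\theta,\eta$ and let $s\to0$, with $0\le\ell\le\eta\mu\le2\eta\eps$. Write $\exp\xi=\exp(\eps P_1)\exp\xi'$. By \eqref{eq:xi},
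\[
 \xi'=O_\theta(\eps^2)Y+O_\theta(\eps^3)Z_1+O_\theta(\eps^3)Z_2 .
\]
Conjugation by $\exp(\psi_1P_1)$ with $0\le\psi_1\le\eps$ preserves this form. Since $\Omega\ge1$, the norms of $Y$ and $Z_i$ at $L(\lambda)$, with $\lambda$ as in \eqref{eq:Emparan}, are at most their norms at $\Phi_0$. For $r\ge a=8\eta\eps$ in the sector, \eqref{eq:weights} and \eqref{eq:sector} therefore give
\[
 |\xi'|_{\Psi_\eps}\le C_{\theta,\eta}\,\eps^2r^{-1}\le C_{\theta,\eta}\,\eps^{3/2}r^{-1/2}.
\]
For small $s$, Lemma~\ref{lem:compare} applies with $R=\infty$. It yields
\begin{equation}\label{eq:close}
 d(\Phi,\Psi_\eps^{\xi'})\le C\eta\eps+C_{\theta,\eta}\,\eps^{3/2}\qquad(\tfrac14\le r\le\tfrac34),
\end{equation}
where $C$ is independent of $\theta$ and $\eta$.

Cover the semicircle $r=\frac12$ by an upper and a lower arc. Near the upper arc compare $\Phi$ with $\Psi_\eps$. Near the lower arc compare the translates of these maps whose lowest label is $E_1$. In both cases the distance obeys \eqref{eq:close}, and for small $s$ the maps are within distance $1$ of $\Phi_0$. By Lemma~\ref{lem:Yang}, the associated matrices $H$ differ in $C^3$ by a bound of the same form.

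Equations \eqref{eq:varphi} determine $d\varphi$ along the semicircle from $H$, and $\varphi$ is unchanged by translation. By \eqref{eq:b-exact}, the cone errors of the rod $(-1,0)$ for $\Phi$ and $\Psi_\eps$ thus differ by at most $C'\eta\eps+C_{\theta,\eta}\eps^{3/2}$. Fix $\eta<1/(2C')$, small enough for Step 1. For any $\theta$, inequality \eqref{eq:strut} then gives $b_2>0$ at a sufficiently small $s_0$.

\emph{Step 3: $b_1>0$ at $\ell=\eta\mu$.}
Let $0<s\le s_1$. In \eqref{eq:xi}, the coefficients of $P_1,Y,Z_2$ are $O(\mu)$ and that of $Z_1$ is $O(\mu^2)$. Hence $|\xi|_{\Phi_0}\le C_J\mu^{1/2}r^{-1/2}$ in the sector for $r\ge\mu$. Choose $a\simeq_J\mu$ with $a\ge\max(C_J^2,4)\mu$ and $a\notin[\frac12,2]$. Lemma~\ref{lem:compare} bounds $d(\Phi,\Phi_0^\xi)$ on $r\ge a$. By Lemma~\ref{lem:uniform}(1),
\[
 d(\Phi,\Phi_0)\le C_{J,\eta}\quad\text{at }(\rho,z)=(\ell,-1)\text{ and at }(\rho,z)=(1,0).
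\]
The bound at the second point and \eqref{eq:difference} give $|b_2|\le C_{J,\eta}$.

At the first point, $|E_1|_{\Phi_0}\simeq\mu^2$ and $|E_2|_{\Phi_0}\simeq|E_3|_{\Phi_0}\simeq\mu$, with constants depending on $J,\eta$. The $E_2$-component of $e_1$ is $c$. Its $E_3$-component is a fixed nonzero multiple of $s^3$, because $(\ad P_2)^3E_2$ is a nonzero multiple of $E_3$. Applying \eqref{eq:difference} again gives
\[
 b_1\ge\log\frac{1+s^3}\mu-C_{J,\eta}\ge\log\frac1\eps-C'_{J,\eta}.
\]
This is positive for all $s\le s_1$ once $\theta$ is small. Fix such a $\theta$, and then fix $s_0$ by Step 2.

\emph{Step 4: $b_1<0$ at $\ell=\ell_-$.}
Before scaling, the labels are fixed and $\ell_2$ ranges over a compact interval. In the basis $v,(1,0)$, the first three labels are as in Lemma~\ref{lem:straight}(i). By Lemma~\ref{lem:short}, $b_1\to-\infty$ as $\ell\to0$, uniformly for $s_0\le s\le s_1$. Choose $\ell_-$ accordingly.

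The error $b_2$ has opposite signs on one pair of opposite sides of \eqref{eq:box}, and $b_1$ has opposite signs on the other pair. The degree is therefore $\pm1$. For the second chain, take $\kappa=0$ and omit the rod $v$. This is the case $\ell=0$ of Steps 1 and 2, which show that the single cone error changes sign.
\end{proof}

\section{Balance of an arbitrary rod structure}\label{sec:balance}

\subsection{Insertion at a corner}
\begin{proposition}[Insertion]\label{prop:insert}
Let $\mathcal C$ and $\mathcal C'$ be chains with essential charges. Let $v_j,v_{j+1}$ be independent consecutive vectors of $\mathcal C$, and let $B$ be the matrix with these columns. Then the chain obtained from $\mathcal C$ by replacing $v_j,v_{j+1}$ with $B\mathcal C'$ has essential charges.
\end{proposition}
\begin{proof}
Place the junction at the origin. Apply a fixed translation and $L(B)$ to all maps, so that the two rods have vectors $(1,0),(0,1)$ and their cosets contain $1$. This does not change differences of cone errors.

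Let $\Phi_\ell$ be the solution for $\mathcal C$ with lengths $\ell$. In the gauge \eqref{eq:H} with $(A',A'')=(A_1,A_2)$, the matrix $H(0)$ commutes with the torus generated by $iA_1$ and $iA_2$. The seven weights of this torus are distinct, so $H(0)$ is diagonal. It lies in $X$, since $H\in X$ for positive real $w_i$. Thus there are numbers $c_1(\ell),c_2(\ell)>0$ such that
\[
 \varpi(R):=\sup_{r\le2R}d(\Phi_\ell,\Xi_c)\longrightarrow0\quad(R\to0),\qquad
 \Xi_c=L\bigl(\diag(c_1r_1^2,c_2r_2^2)\bigr).
\]
Scaling up about the origin and using Lemma~\ref{lem:uniform}(3) gives
\begin{equation}\label{eq:c}
 b_{j+1}(\ell)-b_j(\ell)=\tfrac12\log(c_2/c_1).
\end{equation}
If $\ell_i\to\ell$, then Proposition~\ref{prop:cont} and Lemma~\ref{lem:uniform}(2) give $\limsup_i\sup_{r=R}d(\Phi_{\ell_i},\Xi_{c(\ell)})\le\varpi(R)$ for small $R$. By the maximum principle, $c_1$ and $c_2$ are continuous in $\ell$.

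Translate the charges of $\mathcal C'$ so that $n'_+=1$ and $n'_-=\exp\xi$. For $t>0$, define charges on the new chain as follows. Keep the charges of the rods of $\mathcal C$ above the junction. Apply $\Delta_t$ to those of $\mathcal C'$. Multiply those of the rods of $\mathcal C$ below the junction on the right by $\exp\Delta_t\xi$. These prescriptions agree on the two shared rods, and all required intersections persist.

Give the old rods lengths $\ell$ and the inserted rods lengths $t\ell'$. Let $\mathbf b_t(\ell,\ell')$ consist of the cone errors of the old finite rods, followed by the errors of the inserted rods minus the error of rod $j$. This differs from the full vector of cone errors by a fixed invertible linear map.

Take any sequences $t_i\to0$ and $(\ell_i,\ell'_i)\to(\ell,\ell')$, with solutions $\Phi_i$. By Proposition~\ref{prop:cont}, $\Phi_i\to\Phi_\ell$, and the first part of $\mathbf b_{t_i}$ tends to $b(\ell)$. For $r\ge t$ in the sector $\rho\ge r/2$, we have $|\Delta_t\xi|_{\Xi_c}\le C(t/r)^{1/2}$. Apply Lemma~\ref{lem:compare} with $\Psi=\Xi_{c(\ell)}$, with $a$ a large fixed multiple of $t_i$, and with $R$ small. As above, the boundary term has upper limit at most $\varpi(R)$. Hence
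\[
 d\bigl(\Phi_i,\Xi_c^{\Delta_{t_i}\xi}\bigr)\le C\bigl(\varpi(R)+o(1)+(t_i/r)^{1/2}\bigr)\qquad(a\le r\le R).
\]
Scale by $1/t_i$, let $i\to\infty$, and then let $R\to0$. As in the proof of Proposition~\ref{prop:cont}, the scaled maps converge to the unique solution for $(\mathcal C',\ell')$ in which $\Xi_c$ replaces $\Phi_0$ in condition (b). The second part of $\mathbf b_{t_i}$ converges to the vector of cone errors of this solution, which we denote by $b'(\ell';c)$.

The sequences were arbitrary. It follows that
\[
 \mathbf b_t(\ell,\ell')\longrightarrow\mathbf b_0(\ell,\ell')=\bigl(b(\ell),\,b'(\ell';c(\ell))\bigr)
\]
locally uniformly, and that $\mathbf b_0$ is continuous.

If $b(\ell)=0$, then $c_1=c_2$ by \eqref{eq:c}. In that case $\Xi_c(\rho,z)=\Phi_0(c_1\rho,c_1z)$, and so $b'(\ell';c)=b'(c_1\ell')$, where $b'$ is the cone-error map of $\mathcal C'$. The linear homotopy from $\mathbf b_0$ to
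\[
 (\ell,\ell')\longmapsto\bigl(b(\ell),\,b'(c_1(\ell)\ell')\bigr)
\]
therefore has a constant zero set. Let $U,U'$ be open sets on which $b,b'$ have nonzero degree. On the set $\{\ell\in U,\ c_1(\ell)\ell'\in U'\}$, the degree of $\mathbf b_0$ is $\deg(b,U,0)\deg(b',U',0)\ne0$. The same holds for $\mathbf b_t$ when $t$ is small.
\end{proof}

\subsection{Reduction of a chain}
\begin{theorem}[Essential charges for integral chains]\label{thm:chains}
Every chain of primitive integral vectors has essential charges.
\end{theorem}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. By Proposition~\ref{prop:insert}, it suffices to obtain the chain from a shorter one by inserting a bubble or a ring. Parallel primitive vectors agree up to sign.

Suppose first that two consecutive vectors are parallel. The two end vectors are independent, so the chain contains a triple $v,v,v'$ or $v',v,v$ with $v,v'$ independent. Delete its middle term. The chain is recovered by inserting the second chain of Proposition~\ref{prop:ring} or its mirror image.

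Suppose now that all consecutive pairs are independent. Choose $v_j$ of largest Euclidean norm among $v_1,\ldots,v_k$. The end vectors have norm one, so $|v_{j\pm1}|\le|v_j|$. If $v_{j-1},v_{j+1}$ are independent, then $v_j=\alpha_1v_{j-1}+\alpha_2v_{j+1}$ with $\alpha_1\alpha_2\ne0$. The strict triangle inequality gives
\[
 |v_j|<(|\alpha_1|+|\alpha_2|)\,|v_j| .
\]
Delete $v_j$, and recover it by inserting the bubble of Proposition~\ref{prop:bubble}.

If $v_{j-1}$ and $v_{j+1}$ both equal $v$, they are not both end vectors. The chain then contains $v,v_j,v,v'$ or $v',v,v_j,v$, with $v,v'$ independent. Delete the two middle terms, and recover them by inserting the first chain of Proposition~\ref{prop:ring} or its mirror image.
\end{proof}

\subsection{The existence theorem}
Consider an admissible rod structure with $k$ finite axis rods and $h$ horizons. The first charge has four parameters. Each later compatible charge has one parameter after a nut and four after a horizon. Translation acts freely and removes five. Compatible charges modulo translation, together with the positive horizon lengths, thus form a manifold $\mathcal P$ of dimension
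\[
 4+(k+1-h)+4h-5+h=k+4h .
\]

\begin{theorem}[Realization of every rod structure]\label{thm:main}
For every admissible rod structure there is a nonempty open subset of $\mathcal P$ at each point of which the lengths of the finite axis rods can be chosen so that all cone errors vanish. Each such choice gives a regular asymptotically flat solution of \eqref{eq:field} with the prescribed rod structure, charges and horizon lengths.
\end{theorem}
\begin{proof}
Omit the horizons and regard the axis rods as a chain. By Theorem~\ref{thm:chains} it has essential charges, with an associated open set $U$. These charges are compatible, because the two vectors at a nut are independent.

Now restore the horizons with small positive lengths, and vary the charges slightly among compatible ones. By Proposition~\ref{prop:cont}, the cone errors converge uniformly on $\overline U$ to those of the chain as the horizon lengths and the variation tend to zero. The degree on $U$ is therefore nonzero for all parameters in a nonempty open subset of $\mathcal P$. For each of them the cone errors have a common zero in $U$, and Proposition~\ref{prop:complete} applies.
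\end{proof}

\begin{corollary}[Solitons of every toric topology]\label{cor:soliton}
Let $M$ be a closed simply connected four-manifold with an effective smooth two-torus action, and let $p$ be a fixed point. Then $\R\times(M\setminus\{p\})$ carries geodesically complete invariant solitons, for an open set of values of the $b_2(M)$ fluxes. If $M$ is not spin, they are not supersymmetric.
\end{corollary}
\begin{proof}
By \cite{OR}, $M\setminus\{p\}$ is described by an admissible rod structure with $h=0$ and $k=b_2(M)$. The changes of $\psi$ along the finite rods, which are the fluxes, are coordinates on $\mathcal P$. Apply Theorem~\ref{thm:main}. Along a geodesic the three Killing momenta are conserved. The functions $\beta^i$ are bounded, and the lapse is bounded above and below. Hence the normal component of the velocity is bounded, and so is its spatial component. This proves completeness. Finally, a Killing spinor requires a spin structure.
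\end{proof}

The manifolds $M$ include all connected sums of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$.

\begin{corollary}[Arbitrary horizon components]\label{cor:horizon}
Every finite disjoint union of copies of $S^3$, $S^1\times S^2$ and lens spaces $L(p,q)$ is the horizon cross-section of a regular solution with nondegenerate horizons.
\end{corollary}
\begin{proof}
Represent each component by a pair of primitive vectors. By the Euclidean algorithm, any two primitive vectors can be joined by a sequence whose consecutive determinants are $\pm1$. Joining the pairs to each other and to the two ends in this way gives an admissible rod structure.
\end{proof}

\begin{remark}[Scope]
The fluxes produced by the induction have widely separated scales, and the horizon rods are short. We do not determine the full subset of $\mathcal P$ on which balance is possible, and we do not claim that the balancing lengths are unique. This subset is proper in general, since there is no nontrivial soliton with vanishing fluxes.
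\end{remark}

\appendix

\section{Construction and regularity of the solutions}\label{app}

\subsection{The model map}\label{app:exist}
We prove the existence part of Proposition~\ref{prop:exist}. Near each break point take the harmonic map $a^Tr_1^{2A'}r_2^{2A''}a$, where $a\in G$ conjugates the adjacent labels to root vectors or zero. Outside a large ball take $\Phi_0^\xi$.

Near an interior point of a rod, each of these maps has the form $a^T\rho^{2A}e^Sa$, with $S$ a smooth function into the Cartan subalgebra. Cut $S$ off while moving along the rod. This leaves two rays with the same label. Join them by a family
\[
 a^Tp(z)^T\rho^{2A}p(z)\,a,
\]
where $p(z)$ is a smooth path in the parabolic subgroup of $A$. This is possible because the identity component of that subgroup is transitive on $X$. The tension is bounded, since $\rho^Ap'p^{-1}\rho^{-A}$ and its $z$-derivative are bounded. Extend the result smoothly over the remaining compact part of $\rho>0$, using contractibility of $X$.

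The resulting map $\Psi$ satisfies (a) and (b). By \eqref{eq:weights} and \eqref{eq:tension}, its tension is at most $C(1+r)^{-5/2}$. Solve the Dirichlet problem with boundary values $\Psi$ on an axisymmetric exhaustion of $\rho>0$, as in \cite{Weinstein}. The distance to $\Psi$ is bounded by the Newtonian potential of $|\tau(\Psi)|$, which is $O((1+r)^{-1/2})$. Interior estimates for harmonic maps into nonpositive curvature give a convergent subsequence, and its limit is a solution. \qed

\subsection{The complex gauge}\label{app:Yang}
We prove Lemma~\ref{lem:Yang}. The harmonic-map equation is $d(\rho\,{*}\Phi^{-1}d\Phi)=0$. In the conformal coordinates $r_1,r_2$ it reads $\sum_i\partial_{\bar w_i}(\Phi^{-1}\partial_{w_i}\Phi)=0$. This equation is covariant under holomorphic changes of frame, so
\begin{equation}\label{eq:Yang}
 \sum_i\partial_{\bar w_i}(H^{-1}\partial_{w_i}H)=0\qquad(w_1w_2\ne0).
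\end{equation}
It is the Hermitian Yang--Mills equation on a trivial bundle. We use three known facts about it on a ball in $\C^2$.
\begin{enumerate}
\item Every smooth positive Hermitian boundary value extends to a smooth solution \cite{Donaldson}.
\item For two solutions, $\varsigma(H,H')=\tr(H^{-1}H')+\tr(H'^{-1}H)-14$ is nonnegative and subharmonic, and it vanishes only where $H=H'$ \cite{Donaldson}.
\item A smooth solution with $\Lambda^{-1}\le H\le\Lambda$ has interior derivative bounds depending only on $\Lambda$ \cite[Proposition~1]{BS}; see also \cite[Appendix~C]{JW}.
\end{enumerate}

The hypothesis bounds $H$ and $H^{-1}$. Take a closed ball in the given open set. On its boundary choose smooth positive matrices, with the same bounds, that agree with $H$ outside shrinking neighbourhoods of the axes. Let $H_m$ be their extensions by (1). They obey uniform two-sided bounds, by (2) applied with $H'=I$.

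The function $\varsigma(H,H_m)$ is bounded and subharmonic off the axes, so it extends subharmonically. It is bounded by the Poisson integral of its boundary values, which tends to zero. Thus $H_m\to H$ off the axes, and (3) gives smoothness and the derivative bounds. By \eqref{eq:Yang}, the difference of two solutions satisfies a linear elliptic system with controlled smooth coefficients. Schauder estimates give the last assertion. \qed

\subsection{Axes, horizons and infinity}\label{app:complete}
We prove Proposition~\ref{prop:complete}.

\emph{The potentials.}
Place the origin at a break point. Apply a translation, a change of basis in $GL_2(\Z)$ and, if necessary, the reflection $z\mapsto-z$. By admissibility and compatibility, the lower label becomes $E_1$ and the upper label becomes $\iota E_2$. Here $\iota=1$ at a nut and $\iota=0$ at the end of a horizon. The matrix $H$ for $(A',A'')=(A_1,\iota A_2)$ is smooth over the break point and both adjacent open rods. These charts cover the boundary of the orbit space.

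Let $\mathscr C$ be the ring of smooth functions of $(x_1,x_2)$ in such a chart, and let $\mathscr C_+$ denote its positive elements. Put $\hat w=(w_1,w_2^\iota)$ and $y_i=|\hat w_i|^2$. The block Cholesky factors of $H$ are smooth. By \eqref{eq:Phi} they are $\mathsf wn\mathsf w^{-1}$ and $\mathsf w^{-*}L(\lambda)\mathsf w^{-1}$. Hence the functions
\[
 \frac{\lambda_{ij}}{\bar{\hat w}_i\hat w_j},\qquad \frac{\psi_i}{\hat w_i},\qquad
 \frac\chi{\hat w_1\hat w_2},\qquad \frac{\zeta_i}{\hat w_i\hat w_1\hat w_2}
\]
are smooth on $\C^2$. A smooth function with the torus weight of a reduced monomial is that monomial times an element of $\mathscr C$. The numerators are invariant, so
\begin{equation}\label{eq:orders}
\begin{gathered}
 \lambda_{ii}\in y_i\mathscr C_+,\qquad f\in y_1y_2\mathscr C_+,\qquad \lambda_{12},\,\chi\in y_1y_2\mathscr C,\\
 \psi_i\in y_i\mathscr C,\qquad \zeta_i\in y_iy_1y_2\mathscr C .
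\end{gathered}
\end{equation}

Let $\mathscr F$ be the $\mathscr C$-module spanned by $dx_2$ and $x_2^{1-\iota}dx_1$. Since $\rho\,{*du}=\pm(x_1u_{x_1}dx_2-x_2u_{x_2}dx_1)$, the operator $\rho\,{*d}$ maps $y_1^ay_2^{a'}\mathscr C$ into $y_1^ay_2^{a'}\mathscr F$. Thus $\rho\,{*\Upsilon}\in y_1y_2\mathscr F$ and $\rho\,{*\Theta_i}\in y_iy_1y_2\mathscr F$. We also have $\lambda^{ii}\in y_i^{-1}\mathscr C$ and $\lambda^{12}\in\mathscr C$. Consequently
\begin{equation}\label{eq:forms}
 d\beta^i\in\mathscr F,\qquad \frac\rho f\,{*\Upsilon}\in\mathscr F .
\end{equation}

\emph{The conformal factor.}
The right side of the first equation in \eqref{eq:varphi} vanishes at the origin. Integration along radial segments gives a solution in $\mathscr C$. It differs from $\varphi$ by a function homogeneous of degree zero. By the second equation, $\partial_{x_1}-\partial_{x_2}$ applied to this function is bounded near the origin. That derivative is homogeneous of degree $-1$, so it vanishes. The difference is therefore constant, and $\varphi\in\mathscr C$. The orbit-space metric in \eqref{eq:fields} is
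\[
 e^{2\omega}(dr_1^2+dr_2^2),\qquad e^{2\omega}=e^{2\varphi}y_1y_2/f\in\mathscr C_+ .
\]

On $x_1=0$, the matrix $\mathsf wn\mathsf w^{-1}$ lies in $\exp(\C P_2)$ and commutes with $E_1$. Hence \eqref{eq:b-exact} becomes $e^{2b}=\lim\lambda_{11}/(x_1e^{2\omega})$, which identifies the cone angle as $2\pi e^b$. Since $b=0$, we obtain $\lambda_{11}-x_1e^{2\omega}\in x_1^2\mathscr C$. At a nut the same holds for the second index.

\emph{Axes and nuts.}
For $\iota=1$, the metric on a slice is
\[
 e^{2\omega}\sum_i\bigl(dr_i^2+x_i(d\phi^i)^2\bigr)
 +\sum_i(\lambda_{ii}-x_ie^{2\omega})(d\phi^i)^2+2\lambda_{12}\,d\phi^1d\phi^2 .
\]
The forms $x_id\phi^i$ are smooth in the Cartesian coordinates $r_ie^{\sqrt{-1}\,\phi^i}$, so this metric is smooth and positive. The squared lapse $\rho^2/f$ lies in $\mathscr C_+$, and the shift $\beta^i\partial_{\phi^i}$ is smooth by \eqref{eq:forms}. The form $F$ is smooth by \eqref{eq:orders} and \eqref{eq:forms}. For $\iota=0$ the same argument applies to the axis $x_1=0$.

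\emph{Horizons.}
Let $\iota=0$. By \eqref{eq:forms}, $\beta^i\in\beta^i_H+x_2\mathscr C$ with constants $\beta_H^i$. On $x_2=0$ we have $\mathcal J_2=0$, so $\varphi$ is constant there by \eqref{eq:varphi}. Put $\kappa_H=e^{-\varphi}|_{x_2=0}>0$. Then
\[
 \rho^2/f-\kappa_H^2x_2e^{2\omega}\in x_2^2\mathscr C .
\]
Introduce the angles $\phi^i+\beta_H^it$ and the coordinates $U=-r_2e^{-\kappa_Ht}$ and $V=r_2e^{\kappa_Ht}$. We have
\[
 x_2=-UV,\qquad dr_2^2-\kappa_H^2x_2\,dt^2=-dU\,dV,
\]
and the forms $x_2\,dt$ and $dt\wedge dx_2$ are smooth in $U,V$. By \eqref{eq:orders} and \eqref{eq:forms}, both $g$ and $F$ extend smoothly across $UV=0$. This set is a bifurcate Killing horizon with surface gravity $\kappa_H$.

\emph{Infinity.}
Choose coset representatives and translate so that $n_+=1$ and $\xi\in[\mathfrak n,\mathfrak n]$. Then $\tau(\Phi_0^\xi)=O(r^{-3})$. The barrier $r^{-3/4}$ gives $d(\Phi,\Phi_0^\xi)=O(R^{-3/2})$, where $R^2=r_1^2+r_2^2=2r$.

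Scale the region $R\simeq R_0$ to unit size. By Lemma~\ref{lem:Yang}, $H=I+O(R_0^{-3/2})$ in every $C^j$ on its upper and lower parts, after the appropriate translation. The formulas above then show that the coefficients in \eqref{eq:orders}, as well as $d\beta^i$ and $d\varphi$, differ from their Minkowski values by $O(R_0^{-3/2})$ in every $C^j$.

Summing over dyadic regions gives $\beta^i=\beta^i_\infty+O(R^{-5/2})$ and $\varphi=\varphi_\infty+O(R^{-3/2})$. Choose the integration constants $\beta^i_\infty=0$. The normalization $b_0=0$ gives $\varphi_\infty=0$. This proves the required decay of $g$ and $F$.

\emph{Causality.}
The slices are spacelike, so $t$ is a time function on the exterior. Parametrize a causal curve by $t$. Its projection to the orbit space has speed at most one in the metric $f\rho^{-2}e^{2\omega}(dr_1^2+dr_2^2)$. In this metric infinity is at infinite distance. So is each horizon, because $\rho^2/f\simeq r_2^2$ there. On a bounded interval of $t$, the curve therefore stays over a compact subset of $\Sigma$, where its spatial velocity is bounded. Hence $t$ takes every real value on an inextendible causal curve, and the slices are Cauchy surfaces. \qed

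\end{document}
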